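\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\agr}{agr}
\newcommand{\ff}{\mathbb F}
\newcommand{\KK}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Enabling list decoding up to capacity for Reed-Solomon codes in small characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Reed-Solomon (RS) codes over fields of large characteristic are now known to be list decodable up to capacity in polynomial time. The algorithms behind this result do not cover fields of characteristic two. In this paper we construct, for every fixed prime $p$ and every $\eps>0$, RS codes of length $n$ over a field of characteristic $p$ and size polynomial in $n$, together with a deterministic decoder. For every rate $R$, the decoder finds all codewords within relative distance $1-R-\eps$ of the received word in $O(n^4)$ field operations. It applies to the entire RS code, with no folding and no passage to a subcode, and it also performs list recovery.

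We further show that the list sizes of these codes approach the generalized Singleton bound. The construction and the decoder rely on methods developed for the repair of RS codes.
\end{abstract}

\section{Introduction}

How many errors an RS code can correct efficiently, if the decoder may output a short list, has been a central question of algebraic coding theory since the work of Sudan \cite{Sudan97}. The question was recently answered for fields of large characteristic. Most RS codes in practical use are defined over extensions of $\ff_2$, and this paper is concerned with such fields.

Let $E$ be a finite field and let $E[x]_{<k}$ be the set of polynomials of degree less than $k$ over $E$. Given a set $\Omega=\{\alpha_1,\dots,\alpha_n\}\subseteq E$ of $n$ distinct points, put
\[
 \mathrm{RS}_E(n,k,\Omega)=\{(f(\alpha_1),\dots,f(\alpha_n)):\ f\in E[x]_{<k}\},\qquad R=k/n .
\]
In the problem of \emph{list recovery} the decoder receives sets $S_1,\dots,S_n\subseteq E$ of size at most $\ell$ and must find all $f\in E[x]_{<k}$ for which
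\[
 \agr(f):=|\{i:\ f(\alpha_i)\in S_i\}|
\]
exceeds a given threshold. \emph{List decoding} is the case $\ell=1$. The codes are said to be decodable \emph{up to capacity} if, for an arbitrarily small constant $\eps>0$, this can be done in polynomial time for the threshold
\begin{equation}\label{eq:cap}
 \agr(f)\ge k+\eps n .
\end{equation}
If the list is to contain at most $L$ codewords, then by the generalized Singleton bound \cite{ST23} the relative decoding radius $\rho$ must satisfy
\begin{equation}\label{eq:GSB}
 \rho\le \frac{L}{L+1}(1-R)+o(1).
\end{equation}

The algorithm of \cite{GS99} decodes any RS code up to the Johnson radius $1-\sqrt R$. Capacity was first reached by modifying the code, either by folding it \cite{GR08,GW13} or by passing to a subcode of an RS code whose evaluation points lie in a subfield \cite{GX13,GK16}. For RS codes themselves it was shown in \cite{BGM23,GZ23,AGL24} that random evaluation points attain or approach \eqref{eq:GSB}, but these proofs do not give a decoder. The survey \cite{KR26} lists explicit evaluation points and efficient decoding up to capacity as open problems.

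Brakensiek, Chen, Putterman, Zhang, and Zheng \cite{BCPZZ26} then found a polynomial-time algorithm that reaches capacity for every evaluation set in a sufficiently large prime field; see also \cite{Jer26,HKS26}. Their method derives a differential equation for the message and solves it, and the solving step needs large characteristic ($p>k$ in the account of \cite{HKS26}). Over binary extension fields lists of superpolynomial size do occur \cite{BKR10,Zhu26}, so there one has to expect some restriction on the evaluation points. We are not aware of any family of RS codes of constant rate and fixed characteristic, explicit or not, that was known to be decodable up to capacity in polynomial time.

We therefore consider the following two problems:
\begin{itemize}
\item[(i)] to find RS codes in any fixed characteristic, over fields of polynomial size, that can be decoded up to capacity in polynomial time, and
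\item[(ii)] to do so with lists whose size approaches the limit set by \eqref{eq:GSB}.
\end{itemize}
Both are solved by one family of codes. Theorem~\ref{thm:main} gives a deterministic construction and a deterministic list recovery algorithm for the threshold \eqref{eq:cap}. The algorithm uses $O(n^4)$ field operations, and only the implied constant depends on $\eps$, $\ell$, and the characteristic. Theorem~\ref{thm:list} shows that the same codes approach \eqref{eq:GSB}.

The combinatorial side of the problem has been studied by others. Deterministic constructions of RS codes beyond the Johnson radius are given in \cite{ST23,CGGGRZ26}. According to \cite[Remark 31]{BCCGGPZ26}, Alrabiah, Goyal, and Guruswami have constructed explicit RS codes for which the lists near capacity have dimension $O(\ell/\eps)$. We know that work only from this description, which concerns a combinatorial property. We thus claim no priority for explicit RS codes with small lists. Our contribution is the decoder, and Theorem~\ref{thm:list} shows that it costs essentially nothing in list size.

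The method comes from distributed storage. In \cite{GW17} a lost symbol of an RS code is repaired from traces of the other symbols. Tamo, Ye, and Barg \cite{TYB19} take the evaluation points in extensions of coprime degrees, so that all points but one lie in a proper subfield; related constructions with several subfields appear in \cite{LWJ19}. Chen, Ye, and Barg \cite{CYB20} showed that, after linear transformations that depend on the node, the traces form codewords of a generalized RS code over that subfield, so that errors can be corrected at the level of the traces. They also adjoin a separate auxiliary element for each node, which lets one code serve every repair task. We use these ideas with groups of coordinates in place of nodes. Decoding the traces to many different subfields confines the list to a space of bounded dimension over a field of rational functions. We then repeatedly form a new RS word from suitably weighted traces within one group, and decode it to lower this dimension.

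Sec.~\ref{sec:example} presents the two basic tools in a simple setting. The codes are defined in Sec.~\ref{sec:codes}, the decoder is given in Sec.~\ref{sec:decoder}, and the list size is bounded in Sec.~\ref{sec:list}.

\section{A simple example}\label{sec:example}

In this section we decode an RS code up to capacity under a \emph{promise} about the message. The rest of the paper shows how to do without it.

\subsection{Preliminaries}

\subsubsection{}
Let $F\subseteq E$ be finite fields and let $\omega_1,\dots,\omega_h$ be a basis of $E$ over $F$. It is also a basis of $E(x)$ over $F(x)$. Every $f\in E[x]_{<k}$ can be written uniquely as $f=\sum_a f_a\omega_a$ with $f_a\in F[x]_{<k}$, and we call the $f_a$ the \emph{components} of $f$. If $(\omega_a^*)$ is the trace-dual basis and $\beta\in F$, then $f_a(\beta)=\tr_{E/F}(\omega_a^*f(\beta))$.

\begin{definition}
For a subset $W\subseteq E[x]$, let $\rk_F W$ be the dimension of the $F(x)$-linear span of $W$ in $E(x)$. The \emph{direction} of an affine $F$-subspace $f_0+W$ is the linear space $W$, and its \emph{rank over $F$} is $\rk_FW$. The empty set is regarded as an affine subspace with direction $\{0\}$.
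\end{definition}

The quantity $\rk_F W$ does not increase if $W$ is replaced with a subset, or if $F$ is replaced with a larger subfield of $E$. A small rank does not imply a small dimension: the space $F[x]_{<k}$ has rank one.

\subsubsection{}
We use two standard facts. First, if $|F|=q$, then $y_1,\dots,y_t\in E$ are linearly independent over $F$ if and only if the Moore determinant $\det(y_a^{q^{j}})_{0\le j<t,\,1\le a\le t}$ is nonzero \cite[Lemma 3.51]{LN97}. Second, if $G(x)$ is a square polynomial matrix and $G(\alpha)$ has a kernel of dimension $\kappa$, then $(x-\alpha)^\kappa$ divides $\det G(x)$. To see this, multiply $G$ by a constant invertible matrix so that $\kappa$ of its columns vanish at $\alpha$.

\subsection{Decoding the traces}

When the evaluation points lie in a subfield, the traces of a codeword form several RS codewords that share the same error locations. The next proposition exploits this. It is a version of the linear interpolation used in \cite{BKY03,GW13,GX13}, stated so as to allow points of degree $d>1$.

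\begin{proposition}\label{prop:int}
Let $F\subseteq E$ be finite fields. Let $\beta_1,\dots,\beta_N$ be pairwise nonconjugate over $F$, each of degree $d$ both over $F$ and over $E$. Let $S_i\subseteq E(\beta_i)$, $|S_i|\le\ell$, and let $k\ge1$, $\delta>0$. There is an affine $F$-subspace $\cA\subseteq E[x]_{<k}$ of rank at most $\ell dN/\delta$ over $F$ that contains every $f\in E[x]_{<k}$ with
\begin{equation}\label{eq:wagr}
 d\,|\{i:\ f(\beta_i)\in S_i\}|\ge k+\delta .
\end{equation}
If $[E:F]$, $d$, and $\ell$ are bounded, then $\cA$ can be computed in $O(N^3)$ operations in $F$.
\end{proposition}

\begin{proof}
If $k+\delta>dN$, take $\cA=\emptyset$. Otherwise put $D=\lceil\delta\rceil$. By the assumption on degrees, $(\omega_a)$ is a basis of $E(\beta_i)$ over $F(\beta_i)$. Write each $y\in S_i$ as $\sum_a y_a\omega_a$ with $y_a\in F(\beta_i)$. Let $\mathcal Q$ be the $F$-space of tuples $(Q_0,Q_1,\dots,Q_h)$ of polynomials over $F$ such that $\deg Q_0<k+D$, $\deg Q_a\le D$ for $a\ge1$, and
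\[
 Q_0(\beta_i)+\sum_{a=1}^hQ_a(\beta_i)y_a=0\qquad\text{for all $i$ and all } y\in S_i .
\]
These are at most $\ell dN$ linear conditions over $F$, so $\dim\mathcal Q\ge h(D+1)-\ell dN$. Let $\cA$ be the set of $f\in E[x]_{<k}$ whose components satisfy
\begin{equation}\label{eq:Q}
 Q_0+\sum_{a=1}^hQ_af_a=0\qquad\text{for all }(Q_0,\dots,Q_h)\in\mathcal Q .
\end{equation}
Suppose that $f$ satisfies \eqref{eq:wagr}. The left-hand side of \eqref{eq:Q} is a polynomial over $F$ of degree less than $k+D$. It is divisible by the minimal polynomial of every $\beta_i$ with $f(\beta_i)\in S_i$. These minimal polynomials are distinct and have total degree at least $k+D$, so $f\in\cA$.

To bound the rank we may assume that $\cA\neq\emptyset$. Then \eqref{eq:Q} shows that $Q_0$ is determined by $(Q_1,\dots,Q_h)$. Let $t$ be the dimension of the $F(x)$-span of the vectors $(Q_1,\dots,Q_h)$. This span projects injectively on some $t$ coordinates, so $\dim\mathcal Q\le t(D+1)$. Hence $h-t\le\ell dN/(D+1)\le \ell dN/\delta$. The direction of $\cA$ lies in the orthogonal complement of the span, which has dimension $h-t$.

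A basis of $\mathcal Q$ is found from a linear system of size $O(N)$. Among its $O(N)$ elements we select at most $h+1$ that span $\mathcal Q$ over $F(x)$. Each independence test computes a bounded number of determinants of bounded order and costs $O(N^2)$ operations. The selected tuples turn \eqref{eq:Q} into another linear system of size $O(N)$.
\end{proof}

\subsection{Two rank conditions bound the dimension}

Let $|F|=q$, let $s$ be a positive integer, and put
\[
 M=\binom{5s}{s}.
\]
For each of the $M$ subsets $X\subset\{0,1,\dots,5s-1\}$ of size $s$, let $\nu(X)=\sum_{t\in X}q^t$.

\begin{definition}\label{def:adm}
A nonzero element $\theta$ of an extension of $F$ is \emph{$(s,D)$-admissible} if, for every set $J\subseteq\{0,\dots,D-1\}$ of size $M$, the $M\times M$ matrix $(\theta^{j\nu(X)})_{j\in J,\,X}$ is invertible.
\end{definition}

\begin{lemma}\label{lem:adm}
At most $MD^{M+1}q^{5s}$ elements of any extension of $F$ fail to be $(s,D)$-admissible.
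\end{lemma}

The proof is in Appendix~\ref{app:adm}. The next proposition controls a space through the leading coefficients of its elements, in the spirit of the use of subspace designs in \cite{GX13,GK16}.

\begin{proposition}\label{prop:two}
Let $[E:F]\ge4s$ and let $\theta\in E$ be $(s,D)$-admissible. Let $U\subseteq E[x]_{<D}$ be an $F$-subspace and put $U^\theta=\{u(\theta x):u\in U\}$. If $\rk_FU\le s$ and $\rk_FU^\theta\le4s$, then $\dim_FU\le sM$.
\end{proposition}

\begin{proof}
Polynomials whose leading coefficients are linearly independent over $F$ are linearly independent over $F(x)$. Indeed, in a relation with coefficients in $F[x]$ the terms of highest degree could not cancel. Therefore the leading coefficients of the elements of $U$ lie in an $F$-subspace $H\subseteq E$ of dimension $s$. Likewise, those of $U^\theta$ lie in a subspace $H'$ of dimension $4s$.

If $u\in U$ has degree $j$ and leading coefficient $c$, then $c\in H$ and $\theta^jc\in H'$. Thus the degrees of the nonzero elements of $U$ belong to the set
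\[
 J_0=\{j:\ 0\le j<D,\ \theta^jH\cap H'\ne\{0\}\}.
\]
Filtering $U$ by degree, we obtain $\dim_FU\le s|J_0|$.

Choose bases $h_1,\dots,h_s$ of $H$ and $h_1',\dots,h_{4s}'$ of $H'$. For $j\in J_0$ the Moore determinant of $\theta^jh_1,\dots,\theta^jh_s,h_1',\dots,h_{4s}'$ vanishes. Its Laplace expansion along the first $s$ columns gives
\[
 \sum_X c_X\theta^{j\nu(X)}=0,\qquad
 c_X=\pm\det\big(h_a^{q^t}\big)_{t\in X,\,a}\,\det\big((h'_a)^{q^t}\big)_{t\notin X,\,a}.
\]
The coefficients $c_X$ do not depend on $j$. For $X=\{0,\dots,s-1\}$ the first factor is the Moore determinant of $(h_a)$, and the second is the $q^s$th power of the Moore determinant of $(h_a')$. So this $c_X$ is nonzero. If $J_0$ had $M$ elements, the vector $(c_X)$ would lie in the kernel of one of the matrices in Definition~\ref{def:adm}. Hence $|J_0|<M$.
\end{proof}

\subsection{Decoding under a promise}

Take distinct $\beta_1,\dots,\beta_n\in F$, an integer $s\ge\ell/\eps$, and an $(s,n)$-admissible $\theta\in E$, where $[E:F]\ge4s$. Consider the RS code over $E$ with evaluation points $\alpha_i=\theta\beta_i$. The value of $f$ at $\alpha_i$ is the value of $f(\theta x)$ at $\beta_i$. So Proposition~\ref{prop:int}, with $d=1$ and $\delta=\eps n$, places $f(\theta x)$ in an affine space of rank at most $s$ over $F$ whenever $f$ satisfies \eqref{eq:cap}. This space may be too large to search.

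Suppose, however, that $f$ itself is promised to lie in a known affine space of rank at most $s$ over $F$. By Proposition~\ref{prop:two} the two conditions together leave at most $q^{sM}$ possibilities, and we can check them all.

For this code the promise cannot be derived from the received word. In the general construction we divide the coordinates into groups and give each group its own $\theta$ and its own field. The promise will then follow from the subfields that contain most of the groups. The price is that each $\theta$ serves only one group, which may have far fewer than $k$ coordinates. We make up for this by taking the $\beta_i$ of large degree over $F$.

\section{A family of RS codes decodable up to capacity}\label{sec:codes}

\subsection{Construction}\label{sec:constr}

Fix a prime $p$, a number $\eps\in(0,1)$, and integers $\ell\ge1$ and $s\ge2\ell/\eps$. Note that $s\ge3$ and $1/s\le\eps/2$. Put
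\[
 m=2s^2,\qquad \gamma=\frac1{s^2M},\qquad P=\frac{2(M+2)}{\gamma}.
\]
Since $M\ge5^s$, we have $P>4s^5$. Let $d_1,\dots,d_m,e_1,\dots,e_m$ be the $2m$ smallest primes greater than $P$. None of these parameters depends on $n$. We assume that $n\ge p^2$ and that $n>Md_b^{M+1}$ for all $b\in[m]:=\{1,\dots,m\}$.

Let $q$ be the smallest power of $p$ with $q\ge n^\gamma$, so that $q<pn^\gamma\le n$. Inside a fixed algebraic closure of $\ff_p$ define
\[
 F=\ff_q,\qquad E_b=\ff_{q^{e_b}},\qquad K_b=\ff_{q^{d_be_b}},\qquad
 \KK=\ff_{q^C},\quad\text{where } C=\prod_{b=1}^md_be_b .
\]
Partition $[n]$ into groups $G_1,\dots,G_m$ of size at most $\lceil n/m\rceil\le2n/m$. For each $b\in[m]$ choose
\begin{itemize}
\item elements $\beta_i\in\ff_{q^{d_b}}\setminus F$, $i\in G_b$, that are pairwise nonconjugate over $F$;
\item an $(s,d_bn)$-admissible element $\theta_b\in E_b$.
\end{itemize}
The first choice is possible because there are $(q^{d_b}-q)/d_b\ge n$ conjugacy classes. For the second, note that $e_b-5s\ge e_b/2>(M+2)/\gamma$. Hence
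\begin{equation}\label{eq:count}
 |E_b|\ge n^{M+2}q^{5s}>M(d_bn)^{M+1}q^{5s},
\end{equation}
and Lemma~\ref{lem:adm} applies. Finally, let
\[
 \alpha_i=\theta_b\beta_i\quad(i\in G_b),\qquad \Omega=\{\alpha_1,\dots,\alpha_n\}.
\]
Our codes are $\mathrm{RS}_\KK(n,k,\Omega)$, $1\le k\le n$.

We record the properties that will be used. The primes $d_b$ and $e_b$ are distinct, so the minimal polynomial of $\beta_i$ over $F$ remains irreducible over $E_b$. Consequently:
\begin{itemize}
\item[(a)] For $i\in G_b$ we have $E_b(\alpha_i)=E_b(\beta_i)=K_b$, and the points $\alpha_i$, $i\in G_b$, are pairwise nonconjugate over $E_b$.
\end{itemize}
In particular $\alpha_i\in K_b\setminus F$. Since $K_b\cap K_{b'}=F$ for $b\ne b'$, the $n$ points are distinct.

For $T\subseteq[m]$ put $G_T=\bigcup_{b\in T}G_b$, and let $F_T$ be the extension of $F$ of degree $\prod_{b\notin T}d_be_b$. Thus $F_\emptyset=\KK$, and $F_T$ shrinks as $T$ grows. We have:
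\begin{itemize}
\item[(b)] $K_b\subseteq F_T$ for $b\notin T$, and hence $\alpha_i\in F_T$ for $i\notin G_T$.
\item[(c)] If $T\neq[m]$, then $\bigcap_{b\notin T}F_{T\cup\{b\}}=F$, because the degrees of these fields have no common divisor.
\item[(d)] If $|T|\le s$, then $|G_T|\le2sn/m=n/s\le\eps n/2$.
\end{itemize}

\subsection{Main results}

From now on, implied constants may depend on $p$, $\ell$, and $s$, except where they appear in an exponent.

\begin{theorem}\label{thm:main}
The field $\KK$ has characteristic $p$ and size at most $n^C$, where $C=2^{O(s^3)}$. The field and the set $\Omega$ can be constructed deterministically in time polynomial in $n$. There is a deterministic algorithm that, given $k\le n$ and sets $S_1,\dots,S_n\subseteq\KK$ of size at most $\ell$, finds all $f\in\KK[x]_{<k}$ with $\agr(f)\ge k+\eps n$ using $O(n^4)$ operations in $F$.
\end{theorem}

\begin{theorem}\label{thm:list}
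Let $1\le L\le s$ and $k\le n$. For every word $w\in\KK^n$ and all distinct $f_0,\dots,f_L\in\KK[x]_{<k}$,
\[
 \sum_{j=0}^L|\{i:\ f_j(\alpha_i)=w_i\}|<n+L(k+\eps n).
\]
Consequently, at most $L$ codewords of $\mathrm{RS}_\KK(n,k,\Omega)$ lie within relative distance $\frac L{L+1}(1-R-\eps)$ of $w$.
\end{theorem}

For instance, take $p=2$, $\ell=1$, and $L=\lceil1/\eps\rceil$. The two theorems give RS codes over a field of order $2^{O_\eps(\log n)}$ that are decoded in polynomial time from a $1-R-2\eps$ fraction of errors, with lists of size at most $\lceil1/\eps\rceil$.

\section{The decoder}\label{sec:decoder}

\subsection{The decoding scheme}

Fix $k$ and the sets $S_i$. Call $f\in\KK[x]_{<k}$ a \emph{candidate} if $\agr(f)\ge k+\eps n$. In this section an affine space means an affine $F$-subspace of $\KK[x]_{<k}$, given by a point and a basis of its direction. Its rank is taken over $F$ unless stated otherwise. The decoder rests on two propositions.

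\begin{proposition}\label{prop:start}
An affine space of rank at most $s$ that contains all candidates can be computed in $O(n^3)$ operations.
\end{proposition}

\begin{proposition}\label{prop:step}
Let $\cA$ be an affine space of rank $r$, $1\le r\le s$. One can compute at most $mq^{sM}$ affine subspaces of $\cA$, each of rank less than $r$, whose union contains all candidates in $\cA$. This takes $O(n^3)$ operations, plus $O(n^2)$ operations for each subspace produced.
\end{proposition}

They are proved in Secs.~\ref{sec:start} and~\ref{sec:step}. We first derive the main theorem from them.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $P=2^{O(s)}$, so by Chebyshev's estimates each of the $4s^2$ primes $d_b,e_b$ is $2^{O(s)}$. Hence $C=2^{O(s^3)}$ and $|\KK|=q^C\le n^C$. Since $\KK$ has polynomial size, the field, its subfields, and the elements $\beta_i$ can be found by exhaustive search in polynomial time. Admissibility of an element of $E_b$ is tested by computing at most $(d_bn)^M$ determinants of order $M$. So the $\theta_b$ can also be found in polynomial time.

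The decoder proceeds as follows.
\begin{enumerate}
\item[(i)] Compute the affine space of Proposition~\ref{prop:start}.
\item[(ii)] As long as one of the current spaces has positive rank, replace it with the subspaces given by Proposition~\ref{prop:step}.
\item[(iii)] Every remaining nonempty space consists of one polynomial. Output those that are candidates.
\end{enumerate}
No candidate is lost at any step. The spaces that occur form a tree of depth at most $s$, in which every vertex has at most $mq^{sM}$ children. The number of vertices is at most
\[
 2(mq^{sM})^s=2m^sq^{1/\gamma}\le2m^sp^{1/\gamma}n=O(n).
\]
Each vertex costs $O(n^3)$ operations, which gives $O(n^4)$ in total.
\end{proof}

\subsection{The initial space}\label{sec:start}

Proposition~\ref{prop:int} can be applied over $F_T$ only when $T$ is small, whereas we need a bound on the rank over $F$. The following lemma bridges the gap.

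\begin{lemma}\label{lem:descent}
Let $W\ne\{0\}$ be an $F$-subspace of $\KK[x]$ such that $\rk_{F_T}W\le s$ for all $T\subseteq[m]$ with $|T|\le s$. Then there is a set $T$ with $|T|<s$ and $\rk_FW=\rk_{F_T}W$. In particular, $\rk_FW\le s$.
\end{lemma}

\begin{proof}
The function $\rho(T)=\rk_{F_T}W$ is nondecreasing in $T$, and $\rho(\emptyset)=1$. Start with $T=\emptyset$, and keep adding to $T$ an element that increases $\rho$ for as long as there is one. At every stage $\rho(T)\ge|T|+1$, so by the hypothesis $|T|$ never reaches $s$. We end with a set $T$ such that $|T|<s$ and $\rho(T\cup\{b\})=\rho(T)=:r$ for all $b\notin T$.

Let $g_1,\dots,g_r\in W$ be linearly independent over $F_T(x)$. Every $g\in W$ has a unique expression $g=\sum_jc_jg_j$ with $c_j\in F_T(x)$. Take $b\notin T$. The $g_j$ remain independent over the subfield $F_{T\cup\{b\}}(x)$. Their number equals $\rho(T\cup\{b\})$, so they span $W$ over that subfield too. By uniqueness, $c_j\in F_{T\cup\{b\}}(x)$.

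Now write $c_j$ in lowest terms with a monic denominator. Its coefficients lie in every field $F_{T\cup\{b\}}$, $b\notin T$, and hence in $F$ by (c). Thus $g_1,\dots,g_r$ span $W$ over $F(x)$, and $\rk_FW=r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:start}]
Let $|T|\le s$. By (b), the points $\alpha_i$, $i\notin G_T$, lie in $F_T$. By (d), every candidate satisfies $f(\alpha_i)\in S_i$ for at least $k+\eps n/2$ of them. Apply Proposition~\ref{prop:int} to the fields $F_T\subseteq\KK$ and these points, with $d=1$ and $\delta=\eps n/2$. We obtain an affine space $\cA_T$ that contains all candidates and has rank at most $2\ell/\eps\le s$ over $F_T$.

Let $\cA=\bigcap_{|T|\le s}\cA_T$. The direction of $\cA$ is contained in that of every $\cA_T$. So it is either zero or satisfies the hypothesis of Lemma~\ref{lem:descent}, and $\cA$ has rank at most $s$. The number of sets $T$ is bounded, and the intersection is computed by linear algebra over $F$ in dimension $Ck=O(n)$.
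\end{proof}

\subsection{Relations at the evaluation points}\label{sec:rel}

Let $W\subseteq\KK[x]_{<k}$ be an $F$-subspace with $\rk_FW=r$, $1\le r\le s$. Let $g_1,\dots,g_r\in W$ be linearly independent over $F(x)$. Their components with respect to a basis of $\KK$ over $F$ form a $C\times r$ matrix over $F[x]$. Let $\Delta\in F[x]$ be a nonzero minor of order $r$ of this matrix. By Cramer's rule, every $g\in W$ satisfies
\begin{equation}\label{eq:cramer}
 \Delta g=\sum_{j=1}^rv_j(g)\,g_j,\qquad v_j(g)\in F[x],\quad \deg v_j(g)\le r(k-1)<sn .
\end{equation}
The polynomials $v_j(g)$ are uniquely determined and depend $F$-linearly on $g$.

The values $g_1(\alpha_i),\dots,g_r(\alpha_i)$ need not be independent. For $i\in G_b$ define
\begin{equation}\label{eq:Vi}
 V_i=\Big\{(c_1,\dots,c_r)\in K_b^r:\ \sum_{j=1}^rc_jg_j(\alpha_i)=0\Big\},\qquad \kappa_i=\dim_{K_b}V_i .
\end{equation}
We bound the total number of relations by counting the zeros of a determinant with multiplicities, as is done in \cite{GK16}.

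\begin{lemma}\label{lem:rel}
We have $\sum_{i=1}^n\kappa_i< r(k+\eps n/2)$.
\end{lemma}

\begin{proof}
For every $T$ we have $\rk_{F_T}W\le\rk_FW\le s$. So Lemma~\ref{lem:descent} gives a set $T$ with $|T|<s$ and $\rk_{F_T}W=r$. The polynomials $g_1,\dots,g_r$ span $W$ over $F_T(x)$, and hence are independent over this field. Form the matrix of their components with respect to a basis of $\KK$ over $F_T$. It has an $r\times r$ submatrix $G(x)$ with $\det G\ne0$, and $\deg\det G\le r(k-1)$.

Let $i\in G_b$, where $b\notin T$. By (b), the point $\alpha_i$ and the entries of the vectors of $V_i$ lie in $F_T$. Taking components in \eqref{eq:Vi}, we find that $G(\alpha_i)$ annihilates $V_i$. A basis of $V_i$ over $K_b$ stays independent over $F_T$, so $(x-\alpha_i)^{\kappa_i}$ divides $\det G$. Therefore $\sum_{i\notin G_T}\kappa_i\le r(k-1)$. By (d), the remaining indices contribute at most $r\eps n/2$.
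\end{proof}

\subsection{Lowering the rank}\label{sec:step}

Here we prove Proposition~\ref{prop:step}. Write $\cA=f_0+W$, and use the notation of Sec.~\ref{sec:rel} for $W$. Put
\[
 \bar\kappa_b=\frac1r\sum_{i\in G_b}\kappa_i,\qquad a_b(f)=|\{i\in G_b:\ f(\alpha_i)\in S_i\}| .
\]
By Lemma~\ref{lem:rel}, every candidate $f$ satisfies $\sum_b(a_b(f)-\bar\kappa_b)>\eps n/2$. Hence for some $b\in[m]$
\begin{equation}\label{eq:good}
 a_b(f)\ge\bar\kappa_b+\frac{\eps n}{2m}.
\end{equation}
We try all $m$ values of $b$. For each of them we cover the polynomials $f\in\cA$ that satisfy \eqref{eq:good} by at most $q^{sM}$ subspaces of smaller rank. In the rest of this section $b$ is fixed.

\subsubsection{The multipliers}
We look for polynomials $\lambda_1,\dots,\lambda_r\in E_b[x]$ of degree at most $\lfloor d_b\bar\kappa_b\rfloor$, not all zero, such that
\begin{equation}\label{eq:lambda}
 \sum_{j=1}^rc_j\lambda_j(\alpha_i)=0\qquad\text{for all }i\in G_b\text{ and }(c_1,\dots,c_r)\in V_i .
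\end{equation}
Since $[K_b:E_b]=d_b$, this amounts to $d_b\sum_{i\in G_b}\kappa_i=rd_b\bar\kappa_b$ homogeneous linear equations over $E_b$. There are $r(\lfloor d_b\bar\kappa_b\rfloor+1)$ unknowns, which is more. So a nonzero solution exists.

Let $i\in G_b$. By \eqref{eq:lambda}, the rule $g_j(\alpha_i)\mapsto\lambda_j(\alpha_i)$ defines a $K_b$-linear map from the $K_b$-span of the values $g_j(\alpha_i)$ to $K_b$. Extend this map to $\KK$. Every $K_b$-linear map $\KK\to K_b$ is a trace form, so there is $\mu_i\in\KK$ with
\begin{equation}\label{eq:mu}
 \tr_{\KK/K_b}(\mu_ig_j(\alpha_i))=\lambda_j(\alpha_i),\qquad j=1,\dots,r .
\end{equation}

\subsubsection{The traces form an RS codeword}
For $g\in W$ define
\[
 u_g=\sum_{j=1}^r\lambda_j\,v_j(g)\ \in E_b[x].
\]
By \eqref{eq:cramer}, $\deg u_g<k_b$, where $k_b=\lfloor d_b\bar\kappa_b\rfloor+sn$. Since $\bar\kappa_b\le|G_b|\le n/s^2$ and $d_b>4s^5$, we have $k_b\le d_bn$.

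Let $i\in G_b$. The values $v_j(g)(\alpha_i)$ lie in $K_b$. Evaluating \eqref{eq:cramer} at $\alpha_i$ and using \eqref{eq:mu}, we obtain
\begin{equation}\label{eq:trace}
 \tr_{\KK/K_b}\big(\mu_i\Delta(\alpha_i)g(\alpha_i)\big)=u_g(\alpha_i).
\end{equation}
Thus one weighted trace from each coordinate of $G_b$ gives the values of a single polynomial over $E_b$. This step is the counterpart of the node-dependent transformations in \cite{CYB20}.

\subsubsection{Decoding this codeword}
For $i\in G_b$ let
\[
 S_i'=\big\{\tr_{\KK/K_b}\big(\mu_i\Delta(\alpha_i)(y-f_0(\alpha_i))\big):\ y\in S_i\big\}\subseteq K_b=E_b(\beta_i).
\]
Suppose that $f=f_0+g\in\cA$ satisfies \eqref{eq:good}. By \eqref{eq:trace}, the polynomial $u_g(\theta_bx)$ takes a value in $S_i'$ at $\beta_i$ for at least $a_b(f)$ indices $i\in G_b$. Put $\delta=d_b\eps n/(4m)$. We have $4ms/\eps\le4s^4<d_b$, so $\delta\ge sn$, and
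\[
 d_ba_b(f)\ge d_b\bar\kappa_b+2\delta\ge k_b+\delta .
\]
Apply Proposition~\ref{prop:int} to the fields $F\subseteq E_b$, the points $\beta_i$ of degree $d_b$, the sets $S_i'$, and the parameters $k_b$ and $\delta$. It returns an affine $F$-subspace $\cB\subseteq E_b[x]_{<k_b}$ that contains $u_g(\theta_bx)$ for every such $f$. The rank of $\cB$ is at most
\[
 \frac{\ell d_b|G_b|}{\delta}\le\frac{8\ell}{\eps}\le4s .
\]
Consequently, all $f\in\cA$ that satisfy \eqref{eq:good} lie in the affine space
\[
 \cA'=\{f_0+g:\ g\in W,\ u_g(\theta_bx)\in\cB\}.
\]

\subsubsection{The new subspaces have smaller rank}
If $\cA'$ is empty, there is nothing to do. Otherwise let $W'\subseteq W$ be its direction, and put $U=\{u_g:g\in W'\}\subseteq E_b[x]_{<d_bn}$.

The map $g\mapsto u_g$ is the restriction to $W$ of the $F(x)$-linear map
\[
 \Phi:\ \sum_jc_jg_j\ \longmapsto\ \Delta\sum_jc_j\lambda_j\qquad(c_j\in F(x)),
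\]
which is defined on the $F(x)$-span of $W$. This span has dimension $r$, so $\rk_FU\le r\le s$. On the other hand, $U^{\theta_b}$ lies in the direction of $\cB$, so $\rk_FU^{\theta_b}\le4s$. We are now in the situation of the example in Sec.~\ref{sec:example}, and Proposition~\ref{prop:two} gives $\dim_FU\le sM$.

It follows that the map $f_0+g\mapsto u_g$ splits $\cA'$ into at most $q^{sM}$ fibers. These are the subspaces that we output. The direction of each of them lies in $\ker\Phi$. Since $\Delta\ne0$ and some $\lambda_j\neq0$, the map $\Phi$ is nonzero. So $\ker\Phi$ has dimension at most $r-1$ over $F(x)$, and every fiber has rank less than $r$.

It remains to count operations. The given basis of $W$ has $O(n)$ elements. We select $g_1,\dots,g_r$ among them, and compute $\Delta$ and the polynomials $v_j(g)$ and $u_g$ for all basis elements $g$. This takes $O(n)$ determinants of bounded order and products of polynomials of degree $O(n)$, at a cost of $O(n^2)$ each. The spaces $V_i$, the elements $\mu_i$, and the sets $S_i'$ cost $O(n^2)$ in total. The polynomials $\lambda_j$, the spaces $\cB$ and $\cA'$, and the common direction of the fibers are obtained from linear systems of size $O(n)$. Writing down one fiber takes $O(n^2)$ operations. This proves Proposition~\ref{prop:step}, and with it Theorem~\ref{thm:main}.

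\section{The codes approach the generalized Singleton bound}\label{sec:list}

In this section we prove Theorem~\ref{thm:list}. The passage to a minimal set of codewords follows \cite{GLSTW21,AGL24}, and the partition by a flag of subspaces follows \cite{CZ25}. Lemma~\ref{lem:rel} takes the place of the subspace design property used in \cite{CZ25}.

For a set $\cL\subseteq\KK[x]_{<k}$ and a word $w$, let
\[
 \mathrm{wt}(\cL)=\sum_{i=1}^n\big(|\{f\in\cL:\ f(\alpha_i)=w_i\}|-1\big)_+,
\]
where $a_+=\max(a,0)$. Put $A=k+\eps n$. If the inequality of the theorem fails, then $\mathrm{wt}(\{f_0,\dots,f_L\})\ge LA$. Let $\cL$ be a minimal subset of $\{f_0,\dots,f_L\}$ with
\[
 |\cL|\ge2\qquad\text{and}\qquad\mathrm{wt}(\cL)\ge(|\cL|-1)A .
\]
Every nonempty proper subset $\cL'\subset\cL$ then satisfies $\mathrm{wt}(\cL')\le(|\cL'|-1)A$. After subtracting one codeword from $w$ and from all elements of $\cL$, we may assume that $0\in\cL$.

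Let $W$ be the $F$-span of $\cL$ and let $r=\rk_FW$, so that $1\le r\le L\le s$. Choose $g_1,\dots,g_r\in\cL$ independent over $F(x)$, and use the notation of Sec.~\ref{sec:rel}. For nonzero $f\in\cL$, let $j(f)$ be the largest $j$ with $v_j(f)\ne0$, and let $j(0)=0$. The classes $\cL_j=\{f\in\cL:j(f)=j\}$, $j=0,\dots,r$, are nonempty because $j(g_j)=j$.

Let $t_i$ be the number of classes that contain a polynomial $f$ with $f(\alpha_i)=w_i$. Comparing the contributions of each coordinate, we obtain
\begin{equation}\label{eq:lower}
 \sum_{i=1}^n(t_i-1)_+=\mathrm{wt}(\cL)-\sum_{j=0}^r\mathrm{wt}(\cL_j)
 \ge(|\cL|-1)A-\sum_{j=0}^r(|\cL_j|-1)A=rA .
\end{equation}

We now bound the same sum from above. The polynomial
\[
 \Pi=\prod_{f\in\cL\setminus\{0\}}v_{j(f)}(f)\ \in F[x]
\]
is nonzero and has degree less than $s^2n$. By (a), it vanishes at fewer than $s^2n/d_b$ of the points $\alpha_i$, $i\in G_b$. So the total number of $i$ with $\Pi(\alpha_i)=0$ is less than
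\[
 \frac{ms^2n}{P}<\frac n{2s}\le\frac{\eps n}4 .
\]
For these $i$ we use the trivial bound $t_i-1\le r$.

Suppose that $i\in G_b$, $\Pi(\alpha_i)\ne0$, and $t_i\ge2$. Choose $\phi_1,\dots,\phi_{t_i}\in\cL$ with $j(\phi_1)<\dots<j(\phi_{t_i})$, all taking the value $w_i$ at $\alpha_i$. By \eqref{eq:cramer}, the vectors
\[
 \big(v_1(\phi_a-\phi_1)(\alpha_i),\dots,v_r(\phi_a-\phi_1)(\alpha_i)\big)\in K_b^r,\qquad a=2,\dots,t_i,
\]
belong to $V_i$. The last nonzero entry of the $a$th vector is in position $j(\phi_a)$, so these vectors are linearly independent. Hence $t_i-1\le\kappa_i$.

Together with Lemma~\ref{lem:rel}, these bounds give
\[
 \sum_{i=1}^n(t_i-1)_+<r\Big(k+\frac{\eps n}2\Big)+\frac{r\eps n}4<rA,
\]
which contradicts \eqref{eq:lower}. This proves the inequality in Theorem~\ref{thm:list}.

Finally, $L+1$ codewords within relative distance $\frac L{L+1}(1-R-\eps)$ of $w$ would have total agreement at least $(L+1)n-L(n-k-\eps n)=n+LA$. This proves the second statement of the theorem.

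\section{Concluding remarks}

We have shown that small characteristic is not in itself an obstacle to decoding RS codes up to capacity. The decoder uses linear algebra and a search among $O(n)$ subspaces. It needs no derivatives and no polynomial factorization.

The result is asymptotic. For list decoding with $s=\lceil2/\eps\rceil$ the field has size $n^{2^{O(1/\eps^3)}}$, and the constant in the running time is correspondingly large. Random evaluation points give small lists already over fields of size $O_\eps(n)$ \cite{AGL24}, and it would be interesting to have an efficient decoder over binary fields of that size. Our method depends on the presence of many subfields and says nothing about arbitrary evaluation sets. Finally, the elements $\theta_b$ are found by a polynomial-time search whose exponent depends on $s$. By Lemma~\ref{lem:adm} and \eqref{eq:count}, a random element of $E_b$ is admissible with probability $1-O(1/n)$, but we do not know a closed formula for such an element.

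\appendices
\section{Proof of Lemma~\ref{lem:adm}}\label{app:adm}

The numbers $\nu(X)$ are distinct and less than $q^{5s}$, since their base-$q$ expansions are the indicator vectors of the sets $X$. Denote them by $\nu_1<\dots<\nu_M$. For a set $J=\{j_1<\dots<j_M\}\subseteq\{0,\dots,D-1\}$ consider the polynomial
\[
 P_J(y)=\det\big(y^{j_a\nu_{a'}}\big)_{a,a'=1}^M=\sum_{\pi}\mathrm{sgn}(\pi)\,y^{\sum_aj_a\nu_{\pi(a)}},
\]
where $\pi$ runs over the permutations of $[M]$. If $\pi$ has an inversion, then exchanging the two inverted values strictly increases the exponent. So the largest exponent is attained only by the identity permutation. Therefore $P_J$ is monic, and in particular nonzero in every characteristic. Its degree is less than $MDq^{5s}$.

An element that is not admissible is either zero or a root of some $P_J$. Each $J$ accounts for fewer than $MDq^{5s}$ roots, and there are at most $D^M$ sets $J$. The total, including zero, is at most $MD^{M+1}q^{5s}$.

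\begin{thebibliography}{99}

\bibitem{Sudan97} M.~Sudan, ``Decoding of Reed Solomon codes beyond the error-correction bound,'' \emph{J. Complexity}, vol.~13, no.~1, 1997.

\bibitem{ST23} C.~Shangguan and I.~Tamo, ``Combinatorial list-decoding of Reed-Solomon codes beyond the Johnson radius,'' in \emph{Proc. STOC}, 2020, arXiv:1911.01502.

\bibitem{GS99} V.~Guruswami and M.~Sudan, ``Improved decoding of Reed-Solomon and algebraic-geometry codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~45, no.~6, 1999.

\bibitem{GR08} V.~Guruswami and A.~Rudra, ``Explicit codes achieving list decoding capacity: Error-correction with optimal redundancy,'' \emph{IEEE Trans. Inf. Theory}, vol.~54, no.~1, 2008.

\bibitem{GW13} V.~Guruswami and C.~Wang, ``Linear-algebraic list decoding for variants of Reed-Solomon codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~59, no.~6, 2013.

\bibitem{GX13} V.~Guruswami and C.~Xing, ``List decoding Reed-Solomon, algebraic-geometric, and Gabidulin subcodes up to the Singleton bound,'' in \emph{Proc. STOC}, 2013.

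\bibitem{GK16} V.~Guruswami and S.~Kopparty, ``Explicit subspace designs,'' \emph{Combinatorica}, vol.~36, no.~2, 2016.

\bibitem{BGM23} J.~Brakensiek, S.~Gopi, and V.~Makam, ``Generic Reed-Solomon codes achieve list-decoding capacity,'' in \emph{Proc. STOC}, 2023, arXiv:2206.05256.

\bibitem{GZ23} Z.~Guo and Z.~Zhang, ``Randomly punctured Reed-Solomon codes achieve the list decoding capacity over polynomial-size alphabets,'' in \emph{Proc. FOCS}, 2023.

\bibitem{AGL24} O.~Alrabiah, V.~Guruswami, and R.~Li, ``Randomly punctured Reed-Solomon codes achieve list-decoding capacity over linear-sized fields,'' in \emph{Proc. STOC}, 2024.

\bibitem{KR26} M.~Kumar and N.~Ron-Zewi, ``Advances in list decoding of polynomial codes,'' arXiv:2603.03841, 2026.

\bibitem{BCPZZ26} J.~Brakensiek, Y.~Chen, A.~Putterman, Z.~Zhang, and K.~Z. Zheng, ``Algorithmic list decoding of Reed-Solomon codes up to capacity,'' arXiv:2609.08005, 2026.

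\bibitem{Jer26} F.~G. Jeronimo, ``Algorithmic list decoding at capacity and optimal proximity gaps for Reed-Solomon codes,'' arXiv:2609.05870, 2026.

\bibitem{HKS26} P.~Harsha, M.~Kumar, and R.~Saptharishi, ``Reed-Solomon codes at capacity: Algorithmic list-decoding and proximity gaps,'' arXiv:2610.08610, 2026.

\bibitem{BKR10} E.~Ben-Sasson, S.~Kopparty, and J.~Radhakrishnan, ``Subspace polynomials and limits to list decoding of Reed-Solomon codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~56, no.~1, 2010.

\bibitem{Zhu26} M.~Zhu, ``Superpolynomial lists for Reed-Solomon codes over binary extension fields,'' arXiv:2610.15815, 2026.

\bibitem{CGGGRZ26} A.~Chatterjee, S.~Ghosh, Z.~Guo, R.~Gurjar, R.~Raj, and Z.~Zhang, ``Deterministic constructions of Reed-Solomon codes beyond the Johnson bound,'' arXiv:2610.31922, 2026.

\bibitem{BCCGGPZ26} J.~Brakensiek, Y.~Chen, M.~Cheraghchi, R.~Goyal, V.~Guruswami, A.~Putterman, and Z.~Zhang, ``Explicit subspace evasive sets via subspace designs,'' arXiv:2611.14909, 2026.

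\bibitem{GW17} V.~Guruswami and M.~Wootters, ``Repairing Reed-Solomon codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~63, no.~9, 2017.

\bibitem{TYB19} I.~Tamo, M.~Ye, and A.~Barg, ``The repair problem for Reed-Solomon codes: Optimal repair of single and multiple erasures with almost optimal node size,'' \emph{IEEE Trans. Inf. Theory}, vol.~65, no.~5, 2019.

\bibitem{LWJ19} W.~Li, Z.~Wang, and H.~Jafarkhani, ``On the sub-packetization size and the repair bandwidth of Reed-Solomon codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~65, no.~9, 2019.

\bibitem{CYB20} Z.~Chen, M.~Ye, and A.~Barg, ``Enabling optimal access and error correction for the repair of Reed-Solomon codes,'' \emph{IEEE Trans. Inf. Theory}, vol.~66, no.~12, 2020.

\bibitem{LN97} R.~Lidl and H.~Niederreiter, \emph{Finite Fields}, 2nd ed. Cambridge University Press, 1997.

\bibitem{BKY03} D.~Bleichenbacher, A.~Kiayias, and M.~Yung, ``Decoding of interleaved Reed Solomon codes over noisy data,'' in \emph{Proc. ICALP}, 2003.

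\bibitem{GLSTW21} Z.~Guo, R.~Li, C.~Shangguan, I.~Tamo, and M.~Wootters, ``Improved list-decodability and list-recoverability of Reed-Solomon codes via tree packings,'' in \emph{Proc. FOCS}, 2021.

\bibitem{CZ25} Y.~Chen and Z.~Zhang, ``Explicit folded Reed-Solomon and multiplicity codes achieve relaxed generalized Singleton bounds,'' in \emph{Proc. STOC}, 2025.

\end{thebibliography}
\end{document}
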